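\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\newcommand{\Yb}{\overline Y}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Lim}{\operatorname{Lim}}
\newcommand{\re}{\operatorname{Re}}

\title[Resonant Relaxation of Spherical Star Clusters]{Resonant Relaxation of Spherical Star Clusters as a Limit of the $N$-Body Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the equation of vector resonant relaxation from the deterministic motion of $N$ stars with softened Newtonian attraction, drawn independently from a stable, confined isothermal sphere. On times of order $\sqrt N$ the energy of a star and the length of its angular momentum stay constant, while its orbital plane is transported by a white-noise solution of a nonlinear equation of Euler type. The convergence holds along subsequences, and along the whole sequence for a class of perturbations that dominate the sampling noise. We also prove the law predicted by Rauch and Tremaine: for $1\ll t\ll\sqrt N$ the angular momentum changes by $t/\sqrt N$ times a non-zero, conditionally Gaussian torque. We assume neither weak self-gravity nor Landau damping.
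\end{abstract}

\maketitle

\section{Introduction}

A star cluster is commonly modelled by $N$ equal masses that attract each other and move in the field of a fixed spherical halo. If their total mass is 1, the equations of motion are
\begin{equation}\label{newton}
\dot x_i=v_i,\quad \dot v_i=-\nabla V(x_i)-\frac1N\sum_{j=1}^N\nabla W(x_i-x_j),\quad W(x)=-\frac{G}{\sqrt{\varepsilon^2+|x|^2}},
\end{equation}
where $x_i,v_i\in\R^3$, $V$ is the potential of the halo, $G>0$ is the gravitational constant, and $\varepsilon>0$ is the softening length. For large $N$ the distribution of the stars follows the Vlasov equation. W.~Braun and K.~Hepp proved this for smooth forces in 1977 \cite{BH}, and in 1979 R.~Dobrushin gave an estimate that remains useful up to times of order $\log N$ \cite{Do}. Z.~He and Z.~Lin have recently treated the unsoftened attraction on a short time interval \cite{HL}.

A cluster that is a stable steady state of the Vlasov equation evolves only because $N$ is finite, and much less is known about this slow evolution. E.~Caglioti and F.~Rousset showed in 2007 that certain stable states persist up to times of order $N^{1/8}$ \cite{CR}. In 2021, M.~Duerinckx and L.~Saint-Raymond obtained the Lenard--Balescu correction near thermal equilibrium at times $N^r$, with $r>0$ small \cite{DS}. This correction is expected to become of order one at times of order $N$, a scale that T.~Bodineau and P.~Le Bris have reached for a tagged particle in a free gas \cite{BL}.

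In 1996, K.~Rauch and S.~Tremaine predicted a much faster process, now called vector resonant relaxation \cite{RT}. In a spherical potential each star fills a planar annulus. Together, $N$ annuli with random orientations exert a torque of order $N^{-1/2}$, which persists until the annuli themselves have moved. The orbital planes should therefore turn in a time of order $\sqrt N$. B.~Kocsis and S.~Tremaine studied the resulting system of annuli numerically \cite{KT}, its statistical theory was developed in \cite{FBC,FF}, and Y.~Meiron and B.~Kocsis observed the effect in simulations of globular clusters \cite{MK}. These works rest on formal averaging or on computation, and we know of no rigorous derivation from \eqref{newton}. Classical averaging theorems do not provide one, because the small parameter $N^{-1/2}$ is tied to the number of degrees of freedom.

In this paper we give such a derivation for clusters near a stable isothermal sphere. Our first result, Theorem \ref{thm:av}, justifies the averaging on time intervals of length up to $N$. It shows that the annuli interact through an effective potential, which includes the polarization of the cluster. The second result, Theorem \ref{thm:main}, identifies the dynamics at times of order $\sqrt N$. The fluctuations of the distribution of orbits solve the nonlinear equation \eqref{vrr} with white noise as initial value, and each star follows its characteristics. Theorem \ref{thm:det} gives a unique deterministic limit for larger perturbations. The last result, Theorem \ref{thm:RT}, is the Rauch--Tremaine law. It shows that $\sqrt N$ is exactly the scale at which the planes begin to move.

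We never compare individual solutions of \eqref{newton}. As in \cite{DS}, the bounds come from the invariance of the Gibbs measure. The averaging is a replacement argument in the spirit of the Boltzmann--Gibbs principle of T.~Brox and H.~Rost \cite{BR}. Its main point is an identity showing that undamped oscillations of the cluster, if there are any, do not drive the slow variables. Acoustic waves behave similarly in the incompressible limit \cite{LM}. The passage to the limit is close to F.~Flandoli's construction of white-noise solutions of the Euler equations from point vortices \cite{Fl}, where no fast motion is present.

The softening length is arbitrary but independent of $N$. As in \cite{Fl}, we do not prove uniqueness of the white-noise solutions, and we make no claim about their behaviour for large rescaled times.

Section 2 collects the assumptions and some facts about orbits. In Section 3 we write the equations for the fluctuations and introduce the limit equation. Section 4 contains the long-time bounds, and Section 5 the averaging theorem. The convergence theorems are stated and proved in Section 6.

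\section{Background}

We write $z=(x,v)$ and $\{u,u'\}=\nabla_xu\cdot\nabla_vu'-\nabla_vu\cdot\nabla_xu'$. Fix $\beta>0$, and let $V$ be radial and real-analytic on $\R^3$, with $\Delta V\ge0$ and $e^{-\beta V}$ integrable. An \emph{isothermal sphere} is a probability density
\begin{equation}\label{iso}
f=\mathrm{const}\cdot e^{-\beta E},\qquad E=\tfrac12|v|^2+\Phi(x),\qquad \Phi=V+W*\rho,\qquad \rho=\int f\,dv,
\end{equation}
with $\Phi$ radial. The potential $\Phi$ is analytic and tends to infinity, and $\Delta\Phi>0$ because $\Delta W>0$. We write $\mu(u)$ for the integral of a scalar or vector function $u$ against a measure $\mu$, and regard $f$ as a measure. The scalar product and norm of $L^2(f)$ are $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$, and $\cH$ is the subspace on which $f(u)=0$.

Since $-W$ is a positive superposition of Gaussians, $W(x)=-\int\cos(k\cdot x)w(k)\,dk$ with $w>0$. All moments of $w$ are finite because $W$ is smooth. Let $\cY=L^2(w\,dk;\R^2)$, with scalar product $(\cdot,\cdot)$, and let $Y(x)\in\cY$ be the function $k\mapsto(\cos k\cdot x,\sin k\cdot x)$. The map $Y$ is smooth, it is bounded together with all its derivatives, and
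\begin{equation}\label{factor}
W(x-x')=-(Y(x),Y(x')).
\end{equation}
Define the Hilbert--Schmidt operator $B:\cH\to\cY$ and the operator $A$ on $\cH$ by
\[
Bu=f(uY),\qquad B^*e=(Y-f(Y),e),\qquad A=I-\beta B^*B.
\]
We assume throughout that
\begin{enumerate}
\item[(H1)] $\beta\|B\|^2<1$;
\item[(H2)] $\Phi$ is not a quadratic polynomial.
\end{enumerate}
Up to a positive factor, $\langle u,Au\rangle$ is the second variation of the free energy at $f$. Thus (H1) is the usual condition of thermodynamic stability. It does not require $f$ to be a global minimizer.

\begin{example}
Let $V$ be a polynomial, for instance $|x|^2$. For a bounded function $U$, let $\rho_U$ be the probability density proportional to $e^{-\beta(V+U)}$, and put $c_V=\sup_x\int\rho_0(x')|x-x'|^{-1}dx'$. Suppose that $\beta Gc_V<1/4$. On the set of continuous radial $U$ with $-1/(2\beta)\le U\le0$ we have $\rho_U\le\sqrt e\,\rho_0$. Hence $U\mapsto W*\rho_U$ maps this set into itself, with Lipschitz constant at most $2\sqrt e\,\beta Gc_V<1$. The fixed point gives an isothermal sphere, and Schur's test yields $\beta\|B\|^2\le\beta\sup|W*\rho|\le1/2$. Since $W*\rho$ is negative and tends to zero, it is not a polynomial. So (H1) and (H2) hold for every $\varepsilon>0$.
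\end{example}

We next recall the geometry of motion in the potential $\Phi$; see \cite[Chapter 3]{BT}. Let $L=x\times v$. As $\Delta\Phi>0$, the function $r^3\Phi'(r)$ increases from $0$ to $\infty$ with positive derivative. For each $\ell>0$, the only critical point of $\Phi(r)+\ell^2/(2r^2)$ is therefore a non-degenerate minimum, with value $E_c(\ell)$. The \emph{space of orbits} is the open set
\[
\Omega=\{y=(E,L)\in\R^4:\ L\ne0,\ E>E_c(|L|)\}.
\]
Outside a null set, the map $z\mapsto y(z)=(E,L)$ is a proper submersion onto $\Omega$. Its fibres are 2-tori, each of which projects onto an annulus in the plane orthogonal to $L$. The motion on a fibre is linear, with radial and azimuthal frequencies $\omega_r,\omega_\theta$ that are analytic functions of $(E,|L|)$.

Let $\Pi$ denote the average over the fibres. It is the orthogonal projection of $L^2(f)$ onto the functions of $y$. We identify functions on $\Omega$ with functions of $z$, and denote by $\bar f$ the image of $f$ on $\Omega$. The function $\Yb=\Pi Y$ is bounded and smooth on $\Omega$. The transport operator $T=\{\cdot,E\}$ is skew-adjoint on $L^2(f)$, and $C_c^\infty(\R^6)$ is a core for it, being dense and invariant under the flow.

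\begin{lem}\label{lem:T}
The kernel of $T$ is the range of $\Pi$, and $T$ has no non-zero eigenvalue.
\end{lem}

\begin{proof}
By Fourier expansion on the tori, it suffices to show that the level sets of $n_1\omega_r+n_2\omega_\theta$ are null for all integers $(n_1,n_2)\ne(0,0)$. If one is not, this analytic function equals a constant $c$. When $|L|\to0$ at fixed $E$, the orbit tends to an oscillation along a diameter, with some frequency $\omega_0(E)$, and $\omega_r\to2\omega_0$, $\omega_\theta\to\omega_0$. Hence $(2n_1+n_2)\omega_0(E)=c$.

If $2n_1+n_2\ne0$, then $\omega_0$ is constant. An even potential well is determined by its period function \cite[\S12]{LL}, so $\Phi$ is quadratic. If $2n_1+n_2=0$, then $c=0$ and $\omega_r=2\omega_\theta$. In the limit of circular orbits this reads $\Phi''+3\Phi'/r=4\Phi'/r$, and $\Phi$ is again quadratic. Both cases contradict (H2).
\end{proof}

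Let $\cD=C_c^\infty(\Omega)$. For $\varphi\in\cD$ put $X=\{\varphi,\cdot\}$. Since $\{\varphi,E\}=0$, the flow of $X$ preserves $f$ and commutes with that of $T$. Thus $X$ is skew-adjoint, and $e^{sX}$ commutes with $T$ and, by Lemma \ref{lem:T}, with $\Pi$. In particular $X\Yb=\Pi XY$. For two functions on $\Omega$ we have
\begin{equation}\label{bracket}
\{\varphi,\psi\}=\nabla_L\varphi\cdot(\nabla_L\psi\times L).
\end{equation}

\section{Equations of motion, effective potential and the resonant relaxation equation}

We first rewrite \eqref{newton} in terms of fluctuations, and then describe the equation that they will satisfy in the limit.

\subsection{Equations of motion}
Let $g$ be a bounded function with $f(g)=0$, and let $a=a_N$ satisfy
\begin{equation}\label{amp}
a\ge N^{-1/2},\qquad a\to0,\qquad \frac1{a\sqrt N}\to\sigma\in[0,1].
\end{equation}
Under the probability $\PP$, the initial states $z_1(0),\dots,z_N(0)$ are independent with density $(1+ag)f$. We always take $N$ large. The main case is $g=0$, $a=N^{-1/2}$, in which the stars are simply sampled from $f$. By conservation of energy, the solution $Z(t)=(z_1(t),\dots,z_N(t))$ of \eqref{newton} is global. We define the fluctuation field
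\[
\xi_t=\frac{\mu_t-f}{a},\qquad \mu_t=\frac1N\sum_{i=1}^N\delta_{z_i(t)}.
\]

\begin{prop}
For every $u\in C_c^\infty(\R^6)$,
\begin{align}
\frac d{dt}u(z_i)&=Tu(z_i)-a\big(\{u,Y\}(z_i),\xi_t(Y)\big),\label{star}\\
\frac d{dt}\xi_t(u)&=\xi_t(ATu)-a\big(\xi_t(\{u,Y\}),\xi_t(Y)\big).\label{field}
\end{align}
\end{prop}

\begin{proof}
By \eqref{factor}, each star moves in the potential $\Phi+aU$, where $U=-(Y,\xi_t(Y))$. This gives \eqref{star}. Averaging over $i$ and using $f(Tu)=0$, we get
\[
\frac d{dt}\xi_t(u)=\xi_t(Tu)+f(\{u,U\})+a\,\xi_t(\{u,U\}).
\]
Since $\nabla_vf=-\beta vf$, integration by parts shows that
\[
f(\{u,U\})=-\beta\langle u,TU\rangle=\beta\langle Tu,U\rangle=-\beta\,\xi_t(B^*BTu),
\]
and \eqref{field} follows.
\end{proof}

For $u\in\cD$ the first terms on the right vanish, so the natural slow time is $\tau=at$. The equations are not closed, however, because $\xi_t(Y)$ varies on times of order one.

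\subsection{Effective potential}
By (H1), the operator
\[
D=\big(I-\beta B(I-\Pi)B^*\big)^{-1}
\]
on $\cY$ is bounded and symmetric, with $D\ge I$. We define the \emph{effective potential} of two orbits by
\begin{equation}\label{K}
K(y,y')=-\big(\Yb(y),D\Yb(y')\big).
\end{equation}
With $D$ replaced by $I$, this would be the mutual energy of two annuli, which is the interaction used, without softening, in \cite{KT,FBC}. The factor $D$ accounts for the static deformation of all the other orbits.

\subsection{The resonant relaxation equation}
For a distribution $\eta_\tau$ on $\Omega$, consider the equation
\begin{equation}\label{vrr}
\partial_\tau\eta+\operatorname{div}_L\big(\eta\,\nabla_L\Psi\times L\big)=0,\qquad
\Psi_\tau(y)=\eta_\tau(K(y,\cdot))=-\big(\Yb(y),D\eta_\tau(\Yb)\big).
\end{equation}
Its characteristics are
\begin{equation}\label{char}
\frac{dE}{d\tau}=0,\qquad \frac{dL}{d\tau}=\nabla_L\Psi_\tau(E,L)\times L.
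\end{equation}
On each sphere where $E$ and $|L|$ are constant, this is an incompressible flow. The spheres are coupled through the stream function $\Psi$.

Since $\Yb$ does not have compact support, we must give a meaning to $\eta_\tau(\Yb)$. Let $\eta$ be a random process with paths in $C([0,\infty);H^{-5}_{\rm loc}(\Omega))$ such that
\begin{equation}\label{var}
\EE\,\eta_\tau(\varphi)^2\le C\|\varphi\|^2\qquad(\varphi\in\cD,\ \tau\ge0).
\end{equation}
Call $F:\Omega\to\cY$ \emph{elementary} if it is a finite sum $\sum\varphi_je_j$ with $\varphi_j\in\cD$ and $e_j$ orthonormal. Such functions are dense in $L^2(\bar f;\cY)$ and satisfy $\EE|\eta_\tau(F)|^2\le C\|F\|^2$. Thus $\eta_\tau(F)$ extends by continuity to all $F\in L^2(\bar f;\cY)$, both for each $\tau$ and as a jointly measurable process. Almost surely $\eta_\tau(\Yb)$ is locally square integrable in $\tau$. Since the spheres are compact, \eqref{char} then defines a global flow $\Theta_\tau$ of smooth diffeomorphisms of $\Omega$. This flow preserves the area on each sphere, and hence preserves $\bar f$.

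We call $\eta$ a \emph{solution} of \eqref{vrr} if \eqref{var} holds and, almost surely,
\begin{equation}\label{weak}
\eta_\tau(\varphi)=\eta_0(\varphi)+\int_0^\tau\eta_s(\{\varphi,\Psi_s\})\,ds\qquad(\varphi\in\cD,\ \tau\ge0).
\end{equation}

\begin{prop}\label{prop:lag}
Every solution satisfies $\eta_\tau(\varphi)=\eta_0(\varphi\circ\Theta_\tau)$ almost surely.
\end{prop}

\begin{proof}
The functions $\varphi_s=\varphi\circ\Theta_\tau\circ\Theta_s^{-1}$ are supported in a fixed compact set, are absolutely continuous in $s$ with values in every $C^k$, and satisfy $\partial_s\varphi_s+\{\varphi_s,\Psi_s\}=0$. By \eqref{weak}, $\eta_s$ is absolutely continuous in $H^{-6}_{\rm loc}(\Omega)$, and $\eta_s(\varphi_s)$ has derivative zero.
\end{proof}

\section{Fluctuations over long times}

We now bound $\xi_t$ for all $t\le N$ by comparison with the product measure $\PP_0=f^{\otimes N}$. In this section $F$ and $F'$ are bounded Borel maps from $\R^6$ to a separable real Hilbert space. We write $\mu$ and $\xi$ for $\mu_t$ and $\xi_t$ regarded as functions of the configuration, and set $F_N=\sqrt N(\mu-f)(F)$. We use Bernstein's inequality in Hilbert spaces \cite{Pi}: if $f(F)=0$, $|F|\le b$ and $\|F\|\le s$, then
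\begin{equation}\label{bern}
\PP_0(|F_N|\ge r)\le2\exp\Big(-\frac{r^2}{2s^2+br/\sqrt N}\Big).
\end{equation}
The next estimate is of a kind familiar from the Laplace method in infinite dimensions \cite{Bo}.

\begin{lem}\label{lem:lap}
Let $q$ be a continuous quadratic form such that $q(f(uF))\le\frac\theta2\|u\|^2$ for all $u\in\cH$, where $0<\theta<1$. Then there is $\delta>0$ such that
\[
\sup_N\EE_0\big[e^{q(F_N)}\mathbf 1_{\{|F_N|\le\delta\sqrt N\}}\big]<\infty.
\]
\end{lem}

\begin{proof}
We may assume that $f(F)=0$ and, after passing to a subspace, that the covariance operator $\Sigma$ of $F$ is injective. Split vectors as $s=s^1+s^2$, where $s^1$ is the projection onto the first $n$ eigenvectors of $\Sigma$. The hypothesis with $u=(F,\Sigma^{-1}s^1)$ gives $q(s^1)\le\frac\theta2|\Sigma^{-1/2}s^1|^2$. Choose $p>1$ and $\lambda>0$ with $\theta'=p(\theta+2\lambda\|\Sigma\|)<1$. We have
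\[
q(s)\le q(s^1)+\lambda|s^1|^2+C_\lambda|s^2|^2.
\]
By H\"older's inequality, it suffices to bound the expectations of
\[
\exp\big(\tfrac{\theta'}2|\Sigma^{-1/2}F_N^1|^2\big)\quad\text{and}\quad\exp\big(c|F^2_N|^2\big)
\]
on the event $|F_N|\le\delta\sqrt N$, where $c$ does not depend on $n$.

Fix $n$ so large that the variance of $F^2$ is at most $1/(8c)$. For small $\delta$ and $r\le\delta\sqrt N$, inequality \eqref{bern} gives $\PP_0(|F_N^2|\ge r)\le2e^{-2cr^2}$, which bounds the second expectation. For the first, take $\theta'<\theta''<1$ and apply \eqref{bern} to the components of $\Sigma^{-1/2}F^1$ along a sufficiently fine finite net of unit vectors of $\R^n$. These components have variance 1. For small $\delta$ we obtain
\[
\PP_0(|\Sigma^{-1/2}F_N^1|\ge r)\le Ce^{-\theta''r^2/2}
\]
in the range of $r$ allowed by the event, and this bounds the first expectation.
\end{proof}

\begin{prop}\label{prop:comp}
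There are $C,c,\kappa>0$ such that, for $0\le t\le N$ and every Borel set $O\subset\R^{6N}$,
\begin{equation}\label{comp}
\PP(Z(t)\in O)\le Ce^{CNa^2}\PP_0(O)^\kappa+Ce^{-cN}.
\end{equation}
\end{prop}

\begin{proof}
Let $M=(\mu-f)(Y)$. By \eqref{iso} and \eqref{factor}, the Hamiltonian of \eqref{newton} is $\sum_iE(z_i)-\frac N2|M|^2$ plus a constant. The measure $\Gamma=e^{\beta N|M|^2/2}\,\PP_0$ is therefore invariant. Since $\EE_0(d\PP/d\PP_0)^2=(1+a^2\|g\|^2)^N$, every event $O'$ satisfies
\begin{equation}\label{cs}
\PP(O')\le e^{CNa^2}\PP_0(O')^{1/2}\le e^{CNa^2}\Gamma(O')^{1/2}.
\end{equation}
Choose $p>1$ with $p\beta\|B\|^2<1$. Lemma \ref{lem:lap}, with $F=Y$ and $q=\frac{p\beta}2|\cdot|^2$, and H\"older's inequality give a $\delta>0$ such that
\begin{equation}\label{gam}
\Gamma(O\cap\{|M|\le\delta\})\le C\,\PP_0(O)^{1-1/p}.
\end{equation}
By \eqref{cs} and invariance, the event $\{Z(t)\in O,\ |M(t)|\le\delta\}$ has probability at most the first term of \eqref{comp}, with $\kappa=(1-1/p)/2$.

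It remains to estimate $\PP(|M(t)|>\delta)$. By \eqref{bern}, $\PP_0(|M|\ge\delta/2)\le2e^{-cN}$. Hence, by \eqref{gam}, the shell $\mathcal S=\{\delta/2\le|M|\le\delta\}$ satisfies $\Gamma(\mathcal S)\le Ce^{-cN}$, with a smaller $c$. If $|M(0)|<\delta/2$ and $|M(t)|>\delta$, then
\[
\int_0^N|\dot M(s)|\,\mathbf 1_{\mathcal S}(Z(s))\,ds\ge\delta/2.
\]
Now $|\dot M|\le CN^{-1}\sum_i|v_i|$, and under $\Gamma$ the velocities are Maxwellian and independent of the positions. So this event has $\Gamma$-measure at most $CN\,\Gamma(\mathcal S)$. We apply the first inequality of \eqref{cs} to $\{|M(0)|\ge\delta/2\}$ and the second to the crossing event. As $a\to0$, both probabilities are exponentially small.
\end{proof}

If $f(F')=0$, we call $R(z,z')=(F(z),F'(z'))$ a \emph{factored kernel}. These kernels form a vector space, as one sees by taking direct sums. We identify $R$ with its integral operator on $L^2(f)$, which has trace $f((F,F'))$, and write $\|R\|_2$ for its Hilbert--Schmidt norm. We also put $\xi[R]=(\xi(F),\xi(F'))$, which depends only on the symmetric part of $R$, and
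\[
\Lim=\limsup_{N\to\infty}\ \sup_{0\le t\le N}.
\]

\begin{prop}\label{prop:mom}
With constants independent of $F$ and $F'$, we have
\begin{align}
\sup_{0\le t\le N}\EE|\xi_t(F)|^p&\le C_p\sup|F|^p\qquad(1\le p<\infty),\label{m1}\\
\Lim\EE|\xi_t(F)|^2&\le C\|F\|^2,\label{m2}\\
\Lim\EE\,\xi_t\big(R(z_1(t),\cdot)\big)^2&\le C\|R\|_2^2.\label{m3}
\end{align}
If also $f(F)=0$ and $S$ is the symmetric part of $R$, then
\begin{equation}\label{m4}
\Lim\EE|\xi_t[S]|\le C\big(\|S\|_2+|\tr S|\big).
\end{equation}
\end{prop}

\begin{proof}
Let $|F|\le1$. Then $|\xi(F)|\le2/a\le2\sqrt N$, and \eqref{bern} gives $\PP_0(|\xi(F)|\ge r)\le2e^{-Na^2r^2/6}$. We insert this into \eqref{comp} and integrate over $r\le2\sqrt N$. Since $Na^2\ge1$, we obtain \eqref{m1}.

For \eqref{m4}, it suffices by homogeneity to prove a uniform bound when $\|S\|_2+|\tr S|\le1/4$. Consider the map $\tilde F=(F,F')$ into the product space and the forms $q(s,s')=\pm(s,s')$. They satisfy
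\[
q(\tilde F_N)=\pm Na^2\xi[S],\qquad q(f(u\tilde F))=\pm\langle u,Su\rangle\le\tfrac14\|u\|^2.
\]
Lemma \ref{lem:lap}, applied to $\frac32q$, shows that the variables $e^{q(\tilde F_N)}\mathbf 1_{\{|\tilde F_N|\le\delta\sqrt N\}}$ are uniformly integrable under $\PP_0$. By the central limit theorem in Hilbert spaces, their expectations converge to
\[
\prod_j(1\mp2\lambda_j)^{-1/2}\le\exp\big(|\tr S|+2\|S\|_2^2\big)<2,
\]
where $\lambda_j$ are the eigenvalues of $S$. Markov's inequality and \eqref{bern} now give, for large $N$,
\[
\PP_0(|\xi[S]|\ge r)\le4e^{-Na^2r}+2e^{-c'N}.
\]
Moreover $|\xi[S]|\le C'N$. The constants $c',C'>0$ depend on $F$ and $F'$, but after applying \eqref{comp} and integrating over $r\le C'N$ they occur only in terms that tend to zero. This proves \eqref{m4}.

Taking both factors equal to $F-f(F)$ in \eqref{m4} yields \eqref{m2}. Finally, put $\Sigma=f(F\otimes F)$. The stars are exchangeable and $\mu_t=f+a\xi_t$, so
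\[
\EE\big(F(z_1(t)),\xi_t(F')\big)^2=\EE|\xi_t(\Sigma^{1/2}F')|^2+a\,\EE\big(\xi_t(F'),\xi_t(F\otimes F)\xi_t(F')\big).
\]
The last term is $O(a)$ by \eqref{m1}. Since $\|\Sigma^{1/2}F'\|=\|R\|_2$, estimate \eqref{m3} follows from \eqref{m2}.
\end{proof}

\section{Averaging along the orbits}

We can now close equations \eqref{star} and \eqref{field} for functions of the orbit. We omit the time variable inside the integrals.

\begin{thm}\label{thm:av}
Let $\varphi\in\cD$ and $X=\{\varphi,\cdot\}$. If $t_N\to\infty$ and $t_N\le N$, then both
\begin{gather}
\frac1{t_N}\int_0^{t_N}\Big[\big(\xi(XY),\xi(Y)\big)-\big(\xi(X\Yb),D\xi(\Yb)\big)\Big]dt,\label{av1}\\
\frac1{t_N}\int_0^{t_N}\Big[\big(XY(z_1),\xi(Y)\big)-\big(X\Yb(z_1),D\xi(\Yb)\big)\Big]dt\label{av2}
\end{gather}
tend to zero in $L^1(\PP)$.
\end{thm}

The two integrands are $\xi[S]$ and $\xi(R(z_1,\cdot))$, where $S$ is the symmetric part of the factored kernel
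\[
R(z,z')=\big(XY(z),Y(z')-f(Y)\big)-\big(X\Yb(z),D(\Yb(z')-f(Y))\big).
\]
All factors have mean zero, and as an operator on $\cH$
\[
R=XB^*B-X\Pi B^*DB\Pi.
\]
We will show that both integrands are time derivatives, up to errors that are small by Proposition \ref{prop:mom}.

\subsection{Preliminary lemmas}
Let $\cH_A$ be the space $\cH$ with the equivalent scalar product $\langle u,A^{-1}u'\rangle$. The operator $AT$ is skew-adjoint on $\cH_A$, and the functions $u-f(u)$ with $u\in C_c^\infty(\R^6)$ form a core for it. Eigenvectors are taken in the complexified spaces, with Hermitian scalar products, and $u^c$ is the complex conjugate of $u$. The first lemma is a standard fact about products of unitary groups.

\begin{lem}\label{lem:tensor}
Let $T_1,T_2$ be skew-adjoint operators on real Hilbert spaces $H_1,H_2$. Suppose that an element of $H_1\otimes H_2$ is orthogonal to $u_1\otimes u_2^c$ whenever $T_1u_1=i\omega u_1$ and $T_2u_2=i\omega u_2$ with $\omega\in\R$. Then it lies in the closed span of the tensors $T_1u\otimes u'+u\otimes T_2u'$, where $u,u'$ range over given cores.
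\end{lem}

\begin{proof}
Let $J$ be orthogonal to that span. Then $J$ is invariant under $e^{tT_1}\otimes e^{tT_2}$, so it is a Hilbert--Schmidt operator from $H_2$ to $H_1$ that intertwines the two groups. The eigenspaces of $J^*J$ with non-zero eigenvalue are finite-dimensional and invariant under $e^{tT_2}$. They have orthonormal bases of eigenvectors of $T_2$, which $J$ maps to eigenvectors of $T_1$ with the same eigenvalues. Thus $J$ is a convergent sum of tensors $u_1\otimes u_2^c$ as in the statement, and the given element is orthogonal to $J$.
\end{proof}

The next lemma takes the place of a Landau damping assumption.

\begin{lem}\label{lem:modes}
Let $ATu=i\omega u$ with $\omega\in\R$, and put $h=A^{-1}u$. Then $\langle h,Sh\rangle=0$. If $\omega=0$, then also $\Pi Rh=0$.
\end{lem}

\begin{proof}
We have $Tu=i\omega h$ and $\langle h,Sh\rangle=\re\langle h,Rh\rangle$. Put $U=\beta B^*Bh=h-u$. This is a smooth function of $x$ with bounded derivatives, so it lies in the domain of $X$.

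Let $\omega=0$. Then $u=\Pi u$ by Lemma \ref{lem:T}, so $(I-\Pi)h=(I-\Pi)U$. Applying $B$ gives $Bh-B\Pi h=\beta B(I-\Pi)B^*Bh$, that is, $Bh=DB\Pi h$. Therefore $\beta Rh=X(I-\Pi)U$. It follows that $\Pi Rh=0$ and
\[
\beta\re\langle h,Rh\rangle=\re\big\langle(I-\Pi)U,X(I-\Pi)U\big\rangle=0.
\]

Let $\omega\ne0$. Then $\Pi h=(i\omega)^{-1}\Pi Tu=0$, so $\beta Rh=XU$ and
\[
\beta\re\langle h,Rh\rangle=\re\langle u+U,XU\rangle=\re\langle u,XU\rangle.
\]
We can write $U=Ju$, where $J=(i\omega)^{-1}T-I$ is self-adjoint and commutes with $e^{sX}$. The complex conjugate of $\psi(s)=\langle u,e^{sX}Ju\rangle$ is therefore $\psi(-s)$. Since $Ju$ lies in the domain of $X$, the even function $\re\psi$ is differentiable. Its derivative at zero, which is $\re\langle u,XU\rangle$, vanishes.
\end{proof}

\begin{lem}\label{lem:trace}
We have $\tr(SA^{-1})=0$.
\end{lem}

\begin{proof}
As $A^{-1}$ is symmetric, we may replace $S$ by $R$. Let $Q=(I-\beta BB^*)^{-1}$. Then $BA^{-1}=QB$ and $A^{-1}=I+\beta B^*QB$, so
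\[
B\Pi A^{-1}\Pi=(Q^{-1}+\beta B\Pi B^*)QB\Pi=D^{-1}QB\Pi.
\]
The operators $B$ and $XB^*$ are Hilbert--Schmidt, and $X\Pi B^*=\Pi XB^*$. By cyclicity of the trace,
\[
\tr(RA^{-1})=\tr(Q\,BXB^*)-\tr(Q\,B\Pi XB^*).
\]
Both terms vanish, because $Q$ is symmetric while $BXB^*$ and $B\Pi XB^*$ are antisymmetric.
\end{proof}

\subsection{Proof of Theorem \ref{thm:av}}
Fix $\delta>0$. By Lemma \ref{lem:modes} and polarization on each eigenspace of $AT$, the kernel $S$ satisfies the hypothesis of Lemma \ref{lem:tensor} with $H_1=H_2=\cH_A$ and $T_1=T_2=AT$. Hence $\|S-S_\delta\|_2\le\delta$, where $S_\delta$ is the symmetric part of a finite sum
\[
\sum_j\big(ATu_j\otimes u_j'+u_j\otimes ATu_j'\big)
\]
with $u_j,u_j'$ in the core described above. All these functions are bounded and have mean zero. Since $AT$ is skew-adjoint on $\cH_A$, we have $\tr(S_\delta A^{-1})=0$. By Lemma \ref{lem:trace},
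\[
|\tr(S-S_\delta)|=\big|\tr\big((S-S_\delta)(I-A^{-1})\big)\big|\le\delta\,\|I-A^{-1}\|_2\le C\delta.
\]
Estimate \eqref{m4} gives $\Lim\EE|\xi_t[S-S_\delta]|\le C\delta$. On the other hand, \eqref{field} and \eqref{m1} show that
\[
\xi_t[S_\delta]=\frac d{dt}\sum_j\xi_t(u_j)\xi_t(u_j')+O(a)
\]
in $L^1(\PP)$, uniformly for $t\le N$. Using \eqref{m1} again for the boundary terms, we see that the time average of $\xi_t[S_\delta]$ is $O(t_N^{-1}+a)$ for fixed $\delta$. Letting $N\to\infty$ and then $\delta\to0$ proves the claim for \eqref{av1}.

For \eqref{av2}, take $H_1=L^2(f)$, $T_1=T$, $H_2=\cH_A$ and $T_2=AT$. By Lemma \ref{lem:T}, only $\omega=0$ occurs in Lemma \ref{lem:tensor}, and then $u_1=\Pi u_1$. Lemma \ref{lem:modes} gives $\langle u_1,RA^{-1}u_2\rangle=0$. Thus $\|R-R_\delta\|_2\le\delta$ for a finite sum
\[
R_\delta=\sum_j\big(Tb_j\otimes u_j+b_j\otimes ATu_j\big),\qquad b_j\in C_c^\infty(\R^6).
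\]
By \eqref{m3}, the contribution of $R-R_\delta$ is at most $C\delta$ in the limit. By \eqref{star}, \eqref{field} and \eqref{m1},
\[
\xi_t\big(R_\delta(z_1(t),\cdot)\big)=\frac d{dt}\sum_jb_j(z_1(t))\,\xi_t(u_j)+O(a),
\]
and we conclude as before. \hfill$\square$

\section{Convergence and the relaxation time}

Define the fluctuations on the space of orbits, and the orbits of the stars, in slow time by
\[
\eta^N_\tau(\varphi)=\xi_{\tau/a}(\varphi),\qquad y_i^N(\tau)=y(z_i(\tau/a)).
\]
By \emph{white noise} we mean the centred Gaussian distribution $\zeta$ on $\Omega$ with $\EE\,\zeta(\varphi)^2=\|\varphi-f(\varphi)\|^2$. Our main result is the following.

\begin{thm}\label{thm:main}
Assume (H1), (H2) and \eqref{amp}, and fix $n\ge1$. The laws of $(\eta^N,y_1^N,\dots,y_n^N)$ are tight on $C([0,\infty);H^{-5}_{\rm loc}(\Omega)\times\R^{4n})$. Every limit point $(\eta,y_1,\dots,y_n)$ has the following properties:
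\begin{itemize}
\item $\eta$ is a solution of \eqref{vrr}, and $\eta_0=(\Pi g)\bar f+\sigma\zeta$ in law;
\item $y_1(0),\dots,y_n(0)$ have law $\bar f$ and are independent of each other and of $\eta_0$;
\item each $y_i$ solves \eqref{char}, so its energy and the length of its angular momentum are constant;
\item if $\sigma>0$, the law of each $\eta_\tau$ is absolutely continuous with respect to that of $\sigma\zeta$.
\end{itemize}
\end{thm}

When the perturbation dominates the sampling noise and avoids nearly radial orbits, no subsequence is needed. The time scale $1/a$ can then be any diverging sequence that is $o(\sqrt N)$.

\begin{thm}\label{thm:det}
Assume in addition that $\sigma=0$ and that $\Pi g$ vanishes outside a set $\{|L|\ge\ell_0,\ E\le E_0\}$ with $\ell_0>0$. Then \eqref{vrr} has a unique solution $\eta$ with $\eta_0=(\Pi g)\bar f$, and it is deterministic. In probability, $\eta^N\to\eta$ and, for all $i$ and $\tau_0$,
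\[
\sup_{\tau\le\tau_0}\big|y_i^N(\tau)-\Theta_\tau(y_i^N(0))\big|\to0.
\]
\end{thm}

The last theorem shows that the motion in Theorem \ref{thm:main} is not trivial. We write $L_1(t)$ for the angular momentum of the first star at the physical time $t$.

\begin{thm}\label{thm:RT}
Assume (H1) and (H2), and let the stars be drawn independently from $f$. If $t_N\to\infty$ and $t_N/\sqrt N\to0$, then
\begin{equation}\label{RT}
\Big(y(z_1(0)),\ \frac{\sqrt N}{t_N}\big(L_1(t_N)-L_1(0)\big)\Big)\longrightarrow(y,\mathcal T)
\end{equation}
in law. Here $y=(E,L)$ has law $\bar f$ and, given $y$, the torque $\mathcal T$ is a centred Gaussian vector whose covariance is that of $y'\mapsto\nabla_LK(y,y')\times L$ under $\bar f$. This covariance is non-zero for every $y\in\Omega$. Moreover, for every $\alpha<1$ there are $c,\tau_0>0$ such that
\begin{equation}\label{sharp}
\liminf_{N\to\infty}\PP\big(|L_1(\tau\sqrt N)-L_1(0)|>c\tau\big)\ge\alpha\qquad(0<\tau\le\tau_0).
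\end{equation}
\end{thm}

\subsection{Proof of Theorem \ref{thm:main}}
Fix $\tau_0$, and note that $\tau_0/a\le N$ for large $N$. For $\varphi\in\cD$, equation \eqref{field} becomes
\begin{equation}\label{slow}
\frac d{d\tau}\eta^N_\tau(\varphi)=-\big(\xi_{\tau/a}(XY),\xi_{\tau/a}(Y)\big).
\end{equation}
If $\varphi$ is supported in a fixed compact set, \eqref{m1} bounds the second moments of $\eta_\tau^N(\varphi)$ and of its derivative by $C\|\varphi\|_{C^1}^2$. We apply this to the products of a cut-off $\chi\in\cD$ with the Fourier modes of a large cube. Since $\sum_{k\in\mathbb Z^4}(1+|k|)^{-6}<\infty$, the processes $\chi\eta^N$ are bounded in $L^2(\PP;H^1([0,\tau_0];H^{-4}))$. They are therefore tight in $C([0,\tau_0];H^{-5})$.

The orbit of a star satisfies
\[
\Big|\frac{dE}{d\tau}\Big|\le C|v|\,|\xi_{\tau/a}(Y)|,\qquad\Big|\frac{dL}{d\tau}\Big|\le C|x|\,|\xi_{\tau/a}(Y)|.
\]
As $|v|^2\le2(E-\Phi(0))$, the first inequality and \eqref{m1} show that $\sup_{\tau\le\tau_0}E$ is tight. So is the supremum of $|x|+|v|$. The derivatives of $y_i^N$ are then bounded in $L^2(0,\tau_0)$ in probability, which completes the proof of tightness.

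The statements about the initial law follow from Lindeberg's central limit theorem. Indeed, $\eta_0^N(\varphi)$ has mean $\langle g,\varphi\rangle$, its variance tends to $\sigma^2\|\varphi-f(\varphi)\|^2$, and the first $n$ stars contribute only $O(1/(aN))$ to it.

Take a convergent subsequence. By Skorokhod's theorem we may assume that it converges almost surely. Estimate \eqref{m2} and Fatou's lemma give \eqref{var}. We claim that, for every bounded Borel map $F:\Omega\to\cY$,
\begin{equation}\label{strong}
\EE\int_0^{\tau_0}|\eta^N_s(F)-\eta_s(F)|^2ds\to0.
\end{equation}
For elementary $F$ this follows from the almost sure convergence and \eqref{m1}. For general $F$ it follows by approximation in $L^2(\bar f;\cY)$, the errors being controlled by \eqref{m2} and \eqref{var}.

We integrate \eqref{slow} and use Theorem \ref{thm:av} with $t_N=\tau/a$. This gives
\[
\eta_\tau^N(\varphi)-\eta_0^N(\varphi)+\int_0^\tau\big(\eta^N_s(X\Yb),D\eta_s^N(\Yb)\big)ds\to0\quad\text{in }L^1.
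\]
By \eqref{strong} we can pass to the limit in the integral, and
\[
-\big(\eta_s(X\Yb),D\eta_s(\Yb)\big)=\eta_s(\{\varphi,\Psi_s\}).
\]
We obtain \eqref{weak} for countable dense sets of $\varphi$ and $\tau$, and then for all of them by continuity.

In the same way, \eqref{star} and \eqref{av2} give
\[
\varphi(y_i(\tau))=\varphi(y_i(0))+\int_0^\tau\{\varphi,\Psi_s\}(y_i(s))\,ds,
\]
where functions in $\cD$ are extended by zero to $\R^4$. If $\varphi$ depends only on $E$ and $|L|$, the integrand vanishes by \eqref{bracket}. Hence $y_i$ stays on its initial sphere, which lies in $\Omega$. Choosing $\varphi$ equal to a component of $L$ near that sphere, we get \eqref{char}.

Finally, let $\sigma>0$. Then $Na^2$ is bounded, and under $\PP_0$ the restriction of $\xi$ to $\cD$ converges in law to $\sigma\zeta$. Let $\mathcal C\subset H^{-5}_{\rm loc}(\Omega)$ be closed. We apply \eqref{comp} to an open metric neighbourhood of $\mathcal C$, let $N\to\infty$, and shrink the neighbourhood. This gives $\PP(\eta_\tau\in\mathcal C)\le C\,\PP(\sigma\zeta\in\mathcal C)^\kappa$, and absolute continuity follows by inner regularity. \hfill$\square$

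\subsection{Proof of Theorem \ref{thm:det}}
A solution exists by Theorem \ref{thm:main}. By Proposition \ref{prop:lag}, any solution has the bounded density $(\Pi g)\circ\Theta_\tau^{-1}$ with respect to $\bar f$. Therefore
\[
m_\tau:=\eta_\tau(\Yb)=\int_\Omega\Yb(\Theta_\tau(y))\,\Pi g(y)\,d\bar f(y),
\]
and $|m_\tau|\le C$. The components of the velocity field in \eqref{char} are $-(\{L_j,\Yb\},Dm_\tau)$, where $L_j$ now denotes a component of $L$. Rotations commute with $\Pi$, so
\[
\{L_j,\Yb\}=\Pi\{L_j,Y\},\qquad\{L_k,\{L_j,\Yb\}\}=\Pi\{L_k,\{L_j,Y\}\}.
\]
These functions are bounded for $E\le E_0$, because $x$ is bounded there. On a sphere $|L|=\ell$, the sum $\sum_k|\{L_k,F\}|^2$ is $\ell^2$ times the squared tangential gradient of $F$. Thus $\Yb$ and $\{L_j,\Yb\}$ are uniformly Lipschitz on the spheres with $\ell\ge\ell_0$ and $E\le E_0$.

Given two sample paths of solutions, let $d(\tau)$ be the supremum of $|\Theta_\tau-\Theta'_\tau|$ over these spheres. Then $|m_\tau-m'_\tau|\le Cd(\tau)$, and consequently $d(\tau)\le C\int_0^\tau d(s)\,ds$. So $d=0$, and the solution is unique and deterministic. Theorem \ref{thm:main} now identifies the limit law of the whole sequence. Both convergence statements follow, the second by the continuous mapping theorem. \hfill$\square$

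\begin{rem}
The normal $L/|L|$ turns at a rate equal to the torque divided by $|L|$. White noise is present on orbits with arbitrarily small $|L|$, so the Lipschitz bound above is lost when $\sigma>0$. This is why Theorem \ref{thm:main} is stated for limit points.
\end{rem}

\subsection{Proof of Theorem \ref{thm:RT}}
Here $g=0$ and $a=N^{-1/2}$, so $at_N\to0$. For $\varphi\in\cD$, equation \eqref{star} and Theorem \ref{thm:av} give, in $L^1(\PP)$,
\[
\frac{\varphi(z_1(t_N))-\varphi(z_1(0))}{at_N}=-\frac1{t_N}\int_0^{t_N}\big(X\Yb(z_1(t)),D\xi_t(\Yb)\big)dt+o(1).
\]
The function $X\Yb$ is a smooth, compactly supported function of $y$. By \eqref{star} and \eqref{m1},
\[
\EE|X\Yb(z_1(t))-X\Yb(z_1(0))|^2\le Ca^2t^2.
\]
For elementary $F$, \eqref{slow} and \eqref{m1} give $\EE|\xi_t(F)-\xi_0(F)|^2\le C_Fa^2t^2$. Approximating $\Yb$ by such functions and using \eqref{m2}, we find that $\EE|\xi_t(\Yb)-\xi_0(\Yb)|^2\to0$ uniformly for $t\le t_N$. Hence
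\[
\frac{\varphi(z_1(t_N))-\varphi(z_1(0))}{at_N}=-\big(X\Yb(z_1(0)),D\xi_0(\Yb)\big)+o(1).
\]
Take $\varphi$ equal to a component of $L$ near a compact subset of $\Omega$. By the tightness in Theorem \ref{thm:main}, $y(z_1(t_N))-y(z_1(0))\to0$ in probability. Letting the compact set exhaust $\Omega$, we see that the last identity holds for the components of $L$ themselves, with an error that tends to zero in probability. By the central limit theorem in $\cY$, the pair $(y(z_1(0)),\xi_0(\Yb))$ converges in law to the independent pair $(y,\zeta(\Yb))$. In view of \eqref{bracket} and \eqref{K}, this proves \eqref{RT}.

Suppose that the covariance vanishes at some $y$, and put $e_j=\{L_j,\Yb\}(y)$ for each component $L_j$. Since $\bar f$ has full support in $\Omega$, the smooth function $y'\mapsto(De_j,\Yb(y'))$ is constant. Applying $\{L_j,\cdot\}$ at $y'=y$ gives $(De_j,e_j)=0$, so $e_j=0$ for all $j$. Now $\Yb(y)$ is the Fourier transform of the distribution of $x$ on the torus $y$, and the $e_j$ are, up to sign, its derivatives under rotations. As $w>0$, this distribution must be invariant under all rotations. That is impossible, because it is carried by a planar annulus that does not contain the origin.

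It follows that $\mathcal T\ne0$ almost surely, and we can choose $c>0$ with $\PP(|\mathcal T|>c)>\alpha$. If \eqref{sharp} failed for a sequence $\tau_k\to0$, there would be an increasing sequence $N_k$ with $\tau_k\sqrt{N_k}\to\infty$ along which the probability in \eqref{sharp} is less than $\alpha$. This contradicts \eqref{RT} for the times $t_{N_k}=\tau_k\sqrt{N_k}$. \hfill$\square$

\end{document}
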